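\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathbf m}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Curvatures along polynomial sequences with application to power obstructions in Apollonian circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

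\begin{abstract}
Let $P$ be a bounded primitive integral Apollonian circle packing, and let $\Phi=AG^2+c$ be an integer-valued polynomial with $A>0$. Every quadratic polynomial with positive leading coefficient has this form. We use class field theory of biquadratic fields to prove that for almost every $x$ the number $\Phi(x)$ is a curvature of $P$, unless it is excluded by a congruence modulo 24 or by one of the reciprocity obstructions of Haag, Kertzer, Rickards, and Stange. This establishes the corrected local-global conjecture with density one along arbitrarily sparse sequences, including the squares and fourth powers on which the original conjecture fails. We apply this theorem to show that the known list of power obstructions is complete in every degree.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Circle counting problem.}
Let $P$ be a bounded Apollonian circle packing and let $N^P(T)$ count its circles of curvature at most $T$. Kontorovich and Oh \cite{KO} showed that
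$$N^P(T)\sim c_PT^\delta,\qquad \delta=1.30568\ldots$$
A power saving was obtained by Vinogradov \cite{V}, through a bisector count in $\mathrm{PSL}(2,\C)$, and independently by Lee and Oh \cite{LO}. Kontorovich and Lutsko \cite{KL} lowered the error term, and Kelmer, Kontorovich, and Lutsko \cite{KKL} determined the relevant spectral gap. Edwards \cite{E} has since reached the Lax--Phillips exponent $(\delta+1)/2$.

Suppose that $P$ is \emph{primitive integral}, that is, its curvatures are integers with no common factor. Then about $T^\delta$ circles share at most $T$ values. Since $\delta>1$, the count suggests that every large integer is a curvature unless something forbids it. Deciding this is the central arithmetic problem about the packing.

\subsection{Local-global problem.}
Graham, Lagarias, Mallows, Wilks, and Yan \cite{GLMWY} and Fuchs and Sanden \cite{FS} conjectured that congruences are the only obstruction for large integers. Fuchs \cite{F} showed that the congruence conditions are determined modulo 24. Following an idea of Sarnak \cite{Sa}, Bourgain and Fuchs \cite{BF} proved that the curvatures have positive density. Bourgain and Kontorovich \cite{BK} then proved that only $O(T^{1-\eta_0})$ admissible integers up to $T$ are missed, for a small $\eta_0>0$.

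The conjecture was disproved by Haag, Kertzer, Rickards, and Stange \cite{HKRS}. They used quadratic and quartic reciprocity to show that many packings miss entire families $un^2$ or $un^4$. On numerical evidence they conjectured that, once their families are removed, only finitely many admissible integers are missed.

\subsection{Sparse sets of curvatures.}
The counterexamples lie in sets with $O(T^{1/2})$ elements up to $T$. Such sets are much smaller than the exceptional set allowed by \cite{BK}, so that theorem says nothing about them. For example, it leaves open whether a packing might miss all numbers $5n^2$, or all $n^6$, or all $n^2+1$, for a reason not yet found.

In the present paper we show that nothing of this kind happens, and that in each such sequence almost every permitted term is a curvature. To our knowledge these are the first density-one results for Apollonian curvatures in sets as sparse as the squares.

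\section{Statement of results}

\subsection{Values of polynomials.}
Let $P$ be a primitive integral packing. An integer is \emph{admissible} if it is congruent modulo 24 to a curvature of $P$. There are six possible sets of admissible residues, and they define the \emph{type} of $P$. In \cite{HKRS} each packing is given an invariant $\chi_2=\pm1$. Packings of types $(6,1)$ and $(6,17)$ have a further invariant $\chi_4$ with $\chi_4^2=\chi_2$. We recall formulae for both in Section \ref{sec:spinors}. We rely on the following two theorems.

\begin{theorem}[Bourgain--Kontorovich \cite{BK}]\label{th:BK}
Let $P$ be bounded. There is $\eta_0>0$ such that the number of admissible integers in $[1,T]$ that are not curvatures of $P$ is $O(T^{1-\eta_0})$.
\end{theorem}

\begin{theorem}[Haag--Kertzer--Rickards--Stange \cite{HKRS}]\label{th:HKRS}
No curvature of $P$ has the form $un^2$ with $u$ as in the following table.
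\begin{center}
\begin{tabular}{c|l|c|c}
Type & Admissible residues & $u$ if $\chi_2=1$ & $u$ if $\chi_2=-1$\\ \hline
$(6,1)$ & $0,1,4,9,12,16$ & none & $1,2,3,6$\\
$(6,5)$ & $0,5,8,12,20,21$ & $2,3$ & $1,6$\\
$(6,13)$ & $0,4,12,13,16,21$ & $2,6$ & $1,3$\\
$(6,17)$ & $0,8,9,12,17,20$ & $3,6$ & $1,2$\\
$(8,7)$ & $3,6,7,10,15,18,19,22$ & $3,6$ & $2$\\
$(8,11)$ & $2,3,6,11,14,15,18,23$ & none & $2,3,6$
\end{tabular}
\end{center}
Furthermore, no curvature has the form $\gamma_0^2n^4$ in the following cases:
\begin{itemize}
\item type $(6,1)$, $\chi_4=-1$, and $\gamma_0\in\{1,2,3,6\}$;
\item type $(6,17)$, $\chi_4=1$, and $\gamma_0\in\{3,6\}$;
\item type $(6,17)$, $\chi_4=-1$, and $\gamma_0\in\{1,2\}$.
\end{itemize}
\end{theorem}

We call these the \emph{obstructed families} of $P$. An integer is \emph{sporadic} if it is admissible, lies in no obstructed family, and is not a curvature. The corrected local-global conjecture states that there are finitely many positive sporadic integers.

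Call a set $X\subset\Z$ \emph{negligible} if for every $\eta>0$ there is a modulus $M$ such that $X$ meets at most $\eta M$ residue classes modulo $M$. We prove the following theorem.

\begin{theorem}\label{th:main}
Let $P$ be a bounded primitive integral Apollonian packing. Let
$$\Phi=AG^2+c,\qquad G\in\Q[x]\text{ non-constant},\quad A,c\in\Q,\quad A>0,$$
and assume $\Phi(\Z)\subset\Z$. Then the set
$$X=\{x\in\Z\colon \Phi(x)\text{ is sporadic}\}$$
is negligible. In particular,
$$\sup_{y\in\mathbb R}\#\bigl(X\cap[y,y+H]\bigr)=o(H)\qquad\text{as }H\to\infty.$$
Moreover, the primes in $X$ have density zero among all primes.
\end{theorem}

\begin{remark}
The Theorem covers all integer-valued quadratic polynomials with positive leading coefficient, all polynomials $vx^{2d}+c$ with $v\ge1$, and the square of any non-constant integer polynomial. Thus the sequence can be sparser than any given power of $T$.
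\end{remark}

\begin{remark}
We do not prove that $X$ is finite, so the corrected conjecture itself remains open. The argument gives no rate of decay, and it does not apply to polynomials of odd degree.
\end{remark}

Here is the idea. Fix a circle of curvature $a$ and consider the circles at a given inversive distance $k$ from it. The condition that one of them has curvature $n$ takes the form: a fixed multiple of $n+a\varepsilon$, where $\varepsilon=k-\sqrt{k^2-1}$, is the norm to $\Q(\varepsilon)$ of an element of a certain lattice in $\Q(\varepsilon,i)$. For a fixed lattice such $n$ are rare. However, we can choose $a$ and $k$ so that $c+a\varepsilon=A\mu^2$, and then
$$\Phi(x)+a\varepsilon=A\bigl(G(x)+i\mu\bigr)\bigl(G(x)-i\mu\bigr)$$
is a fixed multiple of a norm for \emph{every} $x$. What remains is a condition in a finite class group. We meet it by replacing one prime factor of $G(x)+i\mu$ by its conjugate. The quadratic obstruction appears in this argument as a local condition. The quartic obstruction appears as the only character of the class group that such replacements may fail to change.

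The use of prime factors to pass from a genus to a class is classical and goes back to Bernays \cite{Be}. In the study of packings it was used for binary forms in \cite{BF}. The description of circles by lattices in $\Z[i]$ follows \cite{GLMWY,Sa,St,HKRS}. The new ingredients are the identity above and the construction of circles that realize it.

\subsection{Application to power families.}
The first consequence is a zero-one law.

\begin{theorem}\label{th:squares}
Let $P$ be as in Theorem \ref{th:main} and let $u\ge1$ be squarefree. If $un^2$ is not an obstructed family, then $ux^2$ is a curvature whenever it is admissible, for all $x$ outside a negligible set. Thus a square class contains either no positive curvature or almost all of its admissible members.
\end{theorem}

The second says that Theorem \ref{th:HKRS} lists all power obstructions.

\begin{theorem}\label{th:powers}
Let $P$ be as in Theorem \ref{th:main} and let $v,d\ge1$ be integers. If some positive admissible number of the form $vn^d$ lies in no obstructed family, then infinitely many numbers of the form $vn^d$ are curvatures of $P$.
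\end{theorem}

\section{Parametrization}

In this section and the next, $P$ is any primitive integral packing, bounded or not.

\subsection{Spinors.}\label{sec:spinors}
For $\alpha,\beta$ in $\Z[i]$ or $\Z_p[i]=\Z[i]\otimes\Z_p$ write $|\alpha|^2=\alpha\bar\alpha$ and $\langle\alpha,\beta\rangle=\im(\bar\alpha\beta)$. With $a=\langle\alpha,\beta\rangle$, the quadruple
\begin{equation}\label{eq:quad}
\bigl(a,\ |\alpha|^2-a,\ |\beta|^2-a,\ |\alpha+\beta|^2-a\bigr)
\end{equation}
satisfies the Descartes equation. We call $(\alpha,\beta)\in\Z[i]^2$ a \emph{spinor} of $P$ if \eqref{eq:quad} lists the curvatures of four mutually tangent circles of $P$.

\begin{lemma}\label{lem:spinor}
Every curvature $a>0$ of $P$ equals $\langle\alpha,\beta\rangle$ for a spinor of $P$ with $\alpha,\beta$ coprime. Conversely, every coprime pair with $\langle\alpha,\beta\rangle>0$ is a spinor of some primitive packing. The spinors of $P$ are permuted by $\SL(2,\Z)$ and by $\sigma(\alpha,\beta)=(\alpha,i\alpha-\beta)$.
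\end{lemma}

\begin{proof}
Let $(a_1,a_2,a_3,a_4)$ be a quadruple of $P$ with $a_1=a$, and put $R=(a_4-a_1-a_2-a_3)/2$. The Descartes equation gives $R\in\Z$ and $(a+a_2)(a+a_3)=R^2+a^2$. So the Hermitian matrix with diagonal $a+a_2$, $a+a_3$ and upper entry $R+ia$ has rank one. Since $\Z[i]$ is a principal ideal domain, this matrix is $g\,(\bar\alpha,\bar\beta)^T(\alpha,\beta)$ with $\alpha,\beta$ coprime and $g$ a positive integer. As $g$ divides every $a_j$, we have $g=1$, and \eqref{eq:quad} follows.

Conversely, a prime dividing all entries of \eqref{eq:quad} divides $|\alpha|^2$, $|\beta|^2$ and $\bar\alpha\beta$. This is impossible for a coprime pair.

Finally, the pairs $(\beta,-\alpha)$, $(\alpha,\alpha+\beta)$ and $\sigma(\alpha,\beta)$ have quadruples
$$(a_1,a_3,a_2,a_4'),\qquad (a_1,a_2,a_4,a_3'),\qquad (a_2,a_1,a_3,a_4'),$$
where $a_j'=2\sum_{l\neq j}a_l-a_j$. These are again quadruples of $P$, and the first two moves generate $\SL(2,\Z)$.
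\end{proof}

To a circle of curvature $a>0$ we attach the lattice $\Lambda=\Z\alpha+\Z\beta$, which has index $a$ in $\Z[i]$. We write $\Lambda_p=\Lambda\otimes\Z_p$. The form $|\cdot|^2$ on $\Lambda$ has discriminant $-4a^2$. For an odd prime $p\mid a$ it is non-zero modulo $p$, by coprimality. Hence
\begin{equation}\label{eq:rho}
|\lambda|^2\equiv\rho\,\tau(\lambda)^2\pmod p\qquad(\lambda\in\Lambda_p)
\end{equation}
for a unit $\rho$ and a non-zero linear form $\tau$ on $\Lambda/p\Lambda$.

The invariants of $P$ can be read off from any circle of odd prime curvature $a=\ell$. By \cite[\S4]{HKRS},
\begin{equation}\label{eq:chi2}
\chi_2=\leg\rho\ell\ \text{ if }\ell\equiv1\ (\mathrm{mod}\ 4),\qquad
\chi_2=\leg{2\rho}\ell\ \text{ if }\ell\equiv3\ (\mathrm{mod}\ 4).
\end{equation}
If $\ell\equiv1\pmod 8$ and $\chi_2=1$, then by \cite[\S5]{HKRS} the invariant $\chi_4$ is the quartic residue symbol
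\begin{equation}\label{eq:chi4}
\chi_4=\left[\frac\lambda\ell\right],\qquad\lambda\in\Lambda\text{ prime to }\ell.
\end{equation}

\subsection{Circles three steps away.}
Let $t$ be a positive multiple of 6 such that
\begin{equation}\label{eq:t}
t+1=m_1^2-m_1m_2+m_2^2,\qquad\gcd(m_1,m_2)=1.
\end{equation}
Such $m_1,m_2$ exist whenever all prime factors of $t+1$ are $1$ modulo 3. Put
$$k=8t+1,\qquad\Delta=k^2-1=16t(4t+1),$$
$$h(Y_1,Y_2)=(m_1Y_1+m_2Y_2)^2+4t(Y_1^2+Y_1Y_2+Y_2^2)=h_1Y_1^2+h_2Y_1Y_2+h_3Y_2^2.$$
The form $h$ has discriminant $-\Delta$. It is non-zero modulo every prime $p$. This is clear if $p\mid t$. Otherwise $p\ge5$, and the second summand has rank two modulo $p$ while the first has rank one. Write
$$h[\alpha,\beta]=h_1|\alpha|^2+h_2\re(\bar\alpha\beta)+h_3|\beta|^2.$$

\begin{lemma}\label{lem:third}
If $(\alpha,\beta)$ is a spinor of $P$, then $h[\alpha,\beta]-k\langle\alpha,\beta\rangle$ is a curvature of $P$.
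\end{lemma}

\begin{proof}
Put $a=\langle\alpha,\beta\rangle$ and $I=|\alpha|^2+\re(\bar\alpha\beta)+|\beta|^2$. Apply $\sigma$, then the change of basis $(\xi_1,\xi_2)\mapsto(2\xi_2-\xi_1,\xi_2-\xi_1)$, and then $\sigma$ again. We obtain the spinor
$$\alpha'=(2i-1)\alpha-2\beta,\qquad\beta'=-(1+2i)\alpha+(1-2i)\beta,\qquad\langle\alpha',\beta'\rangle=4I-7a.$$
As $m_2-m_1$ and $m_2$ are coprime, the vector
$$\lambda=(m_2-m_1)\alpha'+m_2\beta'=(m_1-2m_2-2im_1)\alpha+(2m_1-m_2-2im_2)\beta$$
is the first entry of an $\SL(2,\Z)$-translate of $(\alpha',\beta')$. So $|\lambda|^2-(4I-7a)$ is a curvature. Expanding gives $|\lambda|^2=|m_1\alpha+m_2\beta|^2+4(t+1)I-8(t+1)a$, and the claim follows.
\end{proof}

Fix a circle of curvature $a>0$ with lattice $\Lambda$. Consider the system
\begin{equation}\label{eq:system}
\langle\alpha,\beta\rangle=a,\qquad h[\alpha,\beta]=n+ka.
\end{equation}
A solution with $\alpha,\beta\in\Lambda$ is a positively oriented basis of $\Lambda$, and hence a spinor of $P$. So \emph{if \eqref{eq:system} has a solution in $\Lambda$, then $n$ is a curvature of $P$.}

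\subsection{Local solutions.}
We say that $n$ is \emph{soluble at $p$} if \eqref{eq:system} has a solution with $\alpha,\beta\in\Lambda_p$.

\begin{lemma}\label{lem:local}
An integer $n$ is soluble at $p$ in each of the following cases.
\begin{enumerate}
\item[(a)] $p=2$, $a$ is odd, and $n+a\equiv1,2$ or $5\pmod 8$.
\item[(b)] $p$ is odd, $p\mid\Delta$, $p\nmid a$, and either $p\nmid n+ka$ or $p\equiv1\pmod4$.
\item[(c)] $p$ is odd, $p\mid a$, $p\nmid\Delta$, and either $p\nmid n$ or $\leg{-\Delta}p=1$.
\item[(d)] $p$ is odd, $p\mid a$, $p\mid t$, and $\leg{\rho n}p=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\SL(2,\Z_p)$ acts simply transitively on the pairs in $\Lambda_p$ with $\langle\alpha,\beta\rangle=a$. So we may replace $h$ by any equivalent form.

In (a) we have $\Lambda_2=\Z_2[i]$, and we may take $h=Y_1^2+8g$ with $g$ integral. Also $k\equiv1\pmod 8$. Choose $y_2\in\{0,1,2\}$ with $1+y_2^2\equiv n+a\pmod 8$. Put $\alpha=y_1+iy_2$ and $\beta=ia/y_1$, so that $\langle\alpha,\beta\rangle=a$. At $y_1=1$ the second equation holds modulo 8, and its derivative in $y_1$ is $2$ modulo 8. Hensel's lemma gives a solution.

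For odd $p$ it suffices to find a point of $\SL(2,\mathbb F_p)$ at which the second equation holds with non-zero differential.

In (b) we have $\Lambda_p=\Z_p[i]$, and we may assume $h\equiv h_0Y_1^2$ with $h_0$ a unit. The equation becomes $h_0|\alpha|^2\equiv n+ka$, where $\alpha$ is an arbitrary non-zero vector modulo $p$. The non-degenerate form $|\alpha|^2$ takes every non-zero value. It also takes the value zero when $p\equiv1\pmod4$.

In (c) and (d), equation \eqref{eq:rho} gives $h[\alpha,\beta]\equiv\rho\,h(\tau(\alpha),\tau(\beta))$. Here $(\tau(\alpha),\tau(\beta))$ is an arbitrary non-zero vector modulo $p$, and the required value is $n$. In (c) the form $h$ is non-degenerate, so it takes all non-zero values. It takes the value zero when $-\Delta$ is a square. In (d) it is the square of a non-zero linear form.
\end{proof}

\section{Norm form model}

\subsection{The norm equation.}\label{sec:norm}
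Keep $a$, $\Lambda$ and $t$ as above. Put
$$K=\Q(\sqrt\Delta),\qquad L=K(i),\qquad\varepsilon=k-\sqrt\Delta,\qquad\omega=\tfrac12(h_2+i\sqrt\Delta).$$
Then $K$ is a real quadratic field and $\varepsilon^2=2k\varepsilon-1$. A bar denotes the non-trivial automorphism of $L/K$, and $\Nm$ denotes the norm from $L$ to $K$. Since $\Nm\omega=h_1h_3$, we have
$$\Nm(h_1\alpha+\omega\beta)=h_1\bigl(h[\alpha,\beta]-\sqrt\Delta\,\langle\alpha,\beta\rangle\bigr).$$
Let $\M$ be the full lattice $h_1\Lambda+\omega\Lambda$ in $L$. Both globally and at each $p$, the system \eqref{eq:system} is equivalent to
\begin{equation}\label{eq:norm}
\Nm s=h_1(n+a\varepsilon),\qquad s\in\M.
\end{equation}

Now let $\Phi=AG^2+c$ be as in Theorem \ref{th:main}. Assume that there are $r,q\in\Q$ with
\begin{equation}\label{eq:rq}
c=A(r^2-q^2),\qquad a=2Aq(r+kq).
\end{equation}
Then $q\ne0$. The number $\mu=r+q\varepsilon$ satisfies $A\mu^2=c+a\varepsilon$. Therefore
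\begin{equation}\label{eq:identity}
\Phi(x)+a\varepsilon=A\cdot\Nm\bigl(G(x)+i\mu\bigr).
\end{equation}

Call a prime $p$ \emph{bad} if $p\mid2a$, or $A$ is not a unit at $p$, or one of the numbers $r$, $q$, $G(x)$ with $x\in\Z$ is not integral at $p$. Let $\Sigma$ be the finite set of primes that are bad or divide $\Delta$.

\begin{lemma}\label{lem:good}
For every $x\in\Z$, the number $\Phi(x)$ is soluble at every prime that is not bad. For $p\notin\Sigma$, the lattice $\M_p$ is an ideal of $\mathcal O_L\otimes\Z_p$ with a generator $\kappa_p$ of norm $h_1A$, and
\begin{equation}\label{eq:standard}
s_p=\kappa_p\bigl(G(x)+i\mu\bigr)
\end{equation}
solves \eqref{eq:norm} with $n=\Phi(x)$.
\end{lemma}

\begin{proof}
Let $p\nmid2a\Delta$. Then $\Lambda_p=\Z_p[i]$ and $\mathcal O_L\otimes\Z_p=\Z_p[i,\omega]$. The module $h_1\Z_p+\omega\Z_p$ is an ideal of $\Z_p[\omega]$. It is generated by any $h_1Y_1+\omega Y_2$ for which $h(Y_1,Y_2)$ is a unit, since this element has norm $h_1h(Y_1,Y_2)$. The same element generates $\M_p$. As $L/K$ is unramified above $p$, every unit is the norm of a unit. This gives $\kappa_p$ for $p\notin\Sigma$, and \eqref{eq:standard} follows from \eqref{eq:identity}.

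Now let $p\mid\Delta$ be a prime that is not bad. The rational part of \eqref{eq:identity} gives
$$\Phi(x)+ka\equiv A\bigl(G(x)^2+(r+kq)^2\bigr)\pmod p.$$
By \eqref{eq:rq}, $r+kq$ is a unit. So the right hand side is non-zero if $p\equiv3\pmod4$, and Lemma \ref{lem:local}(b) applies.
\end{proof}

\subsection{Class invariant.}
We use standard class field theory, for which see \cite{CF}. Let $J_L$ be the group of finite ideles of $L$ and let $\widehat\M=\prod_p\M_p$. Define
$$U=\{\xi\in J_L\colon(\bar\xi/\xi)\widehat\M=\widehat\M\},\qquad\mathcal C=J_L/L^\times U.$$
The group $U$ is open and $L$ has no real place. So $\mathcal C$ is a finite quotient of the idele class group. Note that $U$ contains
\begin{itemize}
\item the finite ideles of $K$;
\item the units of $\mathcal O_L\otimes\Z_p$ for $p\nmid2a\Delta$;
\item the units of $\Z_p[i]$ for $p\nmid a$;
\item the element $1+i$ at $p=2$, if $a$ is odd.
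\end{itemize}

Let $x\in\Z$ and $\nu=h_1(\Phi(x)+a\varepsilon)$. By \eqref{eq:identity}, $\nu$ is totally positive. Suppose that $s\in\widehat\M$ has norm $\nu$. Then $s$ is an idele, and by the Hasse norm theorem $\nu=\Nm s_0$ for some $s_0\in L$. By Hilbert's Theorem 90, $s/s_0=\bar\xi/\xi$ for some $\xi\in J_L$. The class of $\xi$ in $\mathcal C$ does not depend on the choices of $s_0$ and $\xi$. We denote it by $\inv(s)$.

If $\inv(s)=1$, write $\xi=y\xi'$ with $y\in L^\times$ and $\xi'\in U$. Then
$$s_0\bar y/y=s\,\xi'/\bar\xi'\in L\cap\widehat\M=\M.$$
This is a global solution of \eqref{eq:norm}, so $\Phi(x)$ is a curvature.

We call $s$ \emph{standard} if $s_p$ is given by \eqref{eq:standard} for all $p\notin\Sigma$. By Lemma \ref{lem:good}, a standard $s$ exists as soon as $\Phi(x)$ is soluble at the bad primes.

Let $E=L(\theta)$, where $G(\theta)=-i\mu$. Let $\mathcal C_E\subset\mathcal C$ be the image of the ideles of $E$ under the norm. Let $\Psi$ be the group of characters of $\mathcal C$ that are trivial on $\mathcal C_E$.

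From now on $\m$ denotes the Haar probability measure of either $\Zh$ or $\Zh^\times$, viewed as a measure on $\Zh$. In both cases the components $x_p$ are independent. Each residue class modulo $p$ has measure at most $1/(p-1)$, and each non-zero class has measure at least $1/p$.

\begin{prop}\label{prop:flip}
There is an open set $\mathcal V\subset\Zh$ with $\m(\mathcal V)=1$, depending only on $L$, $U$, $\Sigma$, $G$ and $\mu$, with the following property. If $x\in\Z\cap\mathcal V$ has a standard $s$ with $\psi(\inv s)=1$ for all $\psi\in\Psi$, then $\Phi(x)$ is a curvature of $P$.
\end{prop}

\begin{proof}
Let $g\in\mathcal C_E$. Every ray class of $E$ contains a set of primes of absolute degree one of positive density. So there is such a set of primes $\mathfrak Q$ of $E$ for which the prime $\mathfrak P$ of $L$ below $\mathfrak Q$ has class $g$. After discarding finitely many $\mathfrak Q$, we may assume the following. The rational prime $p$ below $\mathfrak Q$ is outside $\Sigma$ and splits completely in $L$. The coefficients of $G$ are integral at $p$. The number $\theta$ is a unit at $\mathfrak Q$; note that $\theta\neq0$ because $G(0)$ is rational.

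Let $b_p\in\mathbb F_p^\times$ be the residue of $\theta$ modulo $\mathfrak Q$. Then
$$x\equiv b_p\pmod p\quad\Longrightarrow\quad\mathfrak P\mid G(x)+i\mu.$$
Keep one $\mathfrak Q$ for each $p$. The events $x\equiv b_p\pmod p$ are independent, and the sum of their measures diverges. So their union $\mathcal V_g$ is open and has measure one. Put $\mathcal V=\bigcap_{g\in\mathcal C_E}\mathcal V_g$.

Let $x$ and $s$ be as in the statement, so that $\inv(s)\in\mathcal C_E$. There is a prime $\mathfrak P$ as above, of class $\inv(s)^{-1}$, that divides $G(x)+i\mu$. Let $\varpi$ be the idele that is a uniformizer at $\mathfrak P$ and 1 elsewhere. By \eqref{eq:standard}, the idele $s\bar\varpi/\varpi$ still lies in $\widehat\M$. It has norm $\nu$ and trivial invariant. Hence $\Phi(x)$ is a curvature.
\end{proof}

\subsection{The remaining characters.}
Let $\psi\in\Psi$, and let $L_\psi$ be the corresponding cyclic extension of $L$. Since $\psi$ is trivial on norms from $E$, we have $L_\psi\subset E$. Since $\psi$ is trivial on the ideles of $K$, we have $\psi(\bar\xi)=\psi(\xi)^{-1}$. So $L_\psi$ is Galois over $K$. For most $k$ this leaves very few possibilities.

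Say that $G$ is \emph{special} if $G=\gamma G_1^2$ with $\gamma\in\Q^\times$ and $G_1\in\Q[x]$ monic.

\begin{lemma}\label{lem:hilbert}
Fix $G$, $r$ and $q\neq0$. For all but $O(T^{1/2}\log T)$ integers $k\in[2,T]$ the following holds. Suppose that $L\subsetneq L'\subset E$, where $L'$ is abelian over $L$ and Galois over $K$. Then $G$ is special and $L'=L(\sqrt{2\gamma\mu})$.
\end{lemma}

\begin{proof}
Let $\theta$ be an indeterminate. Define $\mu=iG(\theta)$, $\varepsilon=(\mu-r)/q$ and $k=(\varepsilon+\varepsilon^{-1})/2$. We obtain a tower of function fields
$$\Q(k)\subset\Q(\mu)\subset\Q(i,\mu)\subset\Q(i,\theta).$$
Apply Hilbert's irreducibility theorem, in its quantitative form \cite[\S\S3.3--3.4]{Se}, to the Galois closure of this tower. For all but $O(T^{1/2}\log T)$ integers $k\le T$, specialization preserves the Galois group. It then preserves the lattice of subfields, and it takes the tower to $\Q\subset K\subset L\subset E$. So it suffices to prove the claim for the function fields.

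Let $L'$ be an intermediate field, abelian of degree $j>1$ over $\Q(i,\mu)$. The place $\mu=\infty$ is totally ramified in $\Q(i,\theta)$, with residue field $\Q(i)$. Hence the Galois group of $L'$ embeds in the roots of unity of $\Q(i)$, and $j$ is 2 or 4. By Kummer theory, $L'$ is generated by $R^{1/j}$ for some $R\in\Q(i)[\mu]$ whose roots have multiplicity less than $j$. The polynomial $R$ is not constant, because $\Q(i)$ is algebraically closed in $\Q(i,\theta)$.

Let $ib\in\C$ be a root of $R$. Since $R(iG(\theta))$ is a $j$-th power, all roots of $G-b$ have even multiplicity. So $G-b$ is a square in $\C[\theta]$. Two non-constant squares cannot differ by a non-zero constant. Therefore $b$ is unique, and so it is rational. Thus $\mu=ib$ is the only finite branch point of $L'$.

If $L'$ is Galois over $\Q(\mu)$, this branch point is fixed by $i\mapsto-i$. Hence $b=0$ and $R$ is a monomial. Its degree is odd, by total ramification at infinity. It follows that $G=\gamma G_0^j$ with $G_0\in\Q[x]$ monic, and that $L'$ is generated by $G_0(\theta)$, which is a $j$-th root of $-i\mu/\gamma$.

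If $j=4$, normality over $\Q(\mu)$ would force $L'$ to contain a fourth root of $i\mu/\gamma$ as well. Then $L'$ would contain a fourth root of $-1$, which it does not. So $j=2$. Finally, $-i\mu/\gamma$ and $2\gamma\mu$ differ by a square, because $-2i=(1-i)^2$.
\end{proof}

We call $k$ \emph{generic} if the conclusion of Lemma \ref{lem:hilbert} holds. For generic $k$, the group $\Psi$ is trivial unless $G$ is special. If $G$ is special, then $\Psi\subset\{1,\psi_0\}$, where $\psi_0$ is the character of $L(\sqrt{2\gamma\mu})/L$. In terms of Hilbert symbols at the primes $\mathfrak p$ of $K$,
$$\psi_0(\xi)=\prod_{\mathfrak p}(\Nm\xi,\,2\gamma\mu)_{\mathfrak p}.$$
For $\xi\in(\Q(i)\otimes\Q_p)^\times$, viewed as an idele supported above $p$, the projection formula gives
\begin{equation}\label{eq:psi0}
\psi_0(\xi)=\bigl(|\xi|^2,\ \Nm_{K/\Q}\,\mu\bigr)_p,\qquad\Nm_{K/\Q}\,\mu=r^2+2krq+q^2.
\end{equation}
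If $\psi_0$ is non-trivial on $U$, then it is not a character of $\mathcal C$, and $\Psi$ is again trivial.

\section{Shifted primes}

\subsection{A sieve bound.}
When $c=0$ we need the fixed circle to have prime curvature. The following lemma is a variant of a theorem of Iwaniec \cite{I1}, and the proof is his. Related statements with applications to packings appear in \cite{FHRSS}.

\begin{lemma}\label{lem:sieve}
Let $w$ be a positive multiple of 6, and suppose that $\ell_0(w\ell_0+1)$ is prime to $M$. Then there are $\gg T(\log T)^{-3/2}$ primes $\ell\le T$ with $\ell\equiv\ell_0\pmod M$ such that all prime factors of $w\ell+1$ are $1$ modulo 3.
\end{lemma}

\begin{proof}
Constants may depend on $w$ and $M$. Sift the numbers $w\ell+1$ by the primes $p\equiv2\pmod3$ that do not divide $wM$. Primes dividing $wM$ divide none of these numbers. This is a sieve problem of dimension $1/2$. By the Bombieri--Vinogradov theorem it has level of distribution $T^{1/2-o(1)}$.

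The half-dimensional sieve has sifting limit 1, and its lower bound function satisfies $f(s)\gg\sqrt{s-1}$ for $1\le s\le2$; see \cite{I2} or \cite[Ch.~14]{FI}. Let $0<\eta<1/10$ and sift up to $z=T^{1/2-\eta}$. For large $T$, at least $C_1\eta^{1/2}T(\log T)^{-3/2}$ numbers survive, with $C_1>0$ independent of $\eta$.

Since $w\ell+1\equiv1\pmod3$, a survivor has an even number of prime factors that are $2$ modulo 3. So an unwanted survivor has the form $mp_1p_2$, where $z\le p_1\le(wT+1)^{1/2}$, the number $p_2\ge p_1$ is prime, and $m\ll T^{2\eta}$ is composed of primes that are $1$ modulo 3. Fix $m$ and $p_1$. The upper bound sieve, applied to the two primes $p_2$ and $(mp_1p_2-1)/w$, leaves
$$\ll\frac{T}{\varphi(m)\,p_1(\log T)^2}$$
choices of $p_2$. For large $T$ we have $\sum1/\varphi(m)\ll(\eta\log T)^{1/2}$ and $\sum1/p_1\ll\eta$. Hence there are at most $C_2\eta^{3/2}T(\log T)^{-3/2}$ unwanted survivors, with $C_2$ independent of $\eta$. Take $\eta$ small.
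\end{proof}

\section{Proof of Theorem \ref{th:main}}

\subsection{Setup.}
Let $\overline X$ be the closure of $X$ in $\Zh$. We show that $\m(\overline X)=0$ for both choices of $\m$. The set $\overline X$ is the decreasing intersection of the sets $X+j!\,\Zh$. So the first choice of $\m$ shows that $X$ is negligible. The second shows that $X$ meets an arbitrarily small proportion of the reduced classes to a suitable modulus. The statement about primes then follows from the prime number theorem in progressions.

The polynomial $\Phi$ extends to a continuous map from $\Zh$ to $\Zh$. Write $D=\deg\Phi$.

Admissibility is a condition modulo 3 together with a condition modulo 8. The admissible classes modulo 3 are $\{0,1\}$ or $\{0,2\}$. Modulo 8 they are $\{0,1,4\}$, $\{0,4,5\}$ or $\{2,3,6,7\}$. By inspection, for every admissible $n_0$ there is an admissible class $a_0$ modulo 24 with
\begin{equation}\label{eq:a0}
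\gcd(a_0,6)=1,\qquad3\nmid n_0+a_0,\qquad n_0+a_0\equiv1,2\text{ or }5\pmod8.
\end{equation}

\subsection{The case $c\neq0$.}
Fix a prime $p_0\equiv1\pmod4$ at which $A$ and $c$ are units. Let $B$ be a large integer and let $S$ be the set of primes up to $B$. We assume $B\ge\max(7,p_0)$. We also assume that outside $S$ the coefficients of $G$ are integral, and that $A$, $c$ and the leading coefficient of $G$ are units there.

Put $M=4\prod_{p\in S}p$. Fix an admissible class $n_0$ modulo $M$, and let
$$\mathcal N=\{x\in\Zh\colon\Phi(x)\equiv n_0\ (\mathrm{mod}\ M)\}.$$
This set is open and closed, and it depends only on the components $x_p$ with $p\in S$. We prove that
\begin{equation}\label{eq:goal}
\m(\overline X\cap\mathcal N)\le\frac{24D}{B}\,\m(\mathcal N).
\end{equation}
Summing over $n_0$ and letting $B\to\infty$ then gives $\m(\overline X)=0$.

\medskip\noindent\emph{Step 1. Local data.}
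For each $p\in S$ choose a unit $a_p\in\Z_p$, different from $-c$, as follows. For $p=2$ and $p=3$, take $a_p\equiv a_0$ modulo 8 and 3 respectively, with $a_0$ as in \eqref{eq:a0}. For $p=p_0$, require $v_p(c+a_p)=1$. For the other $p$, require $p\nmid n_0+a_p$.

Next choose a small non-zero $t_p\in p\Z_p$ such that $\Delta_p=16t_p(4t_p+1)$ lies in the square class of $A(c+a_p)$. Put $k_p=8t_p+1$, and let $\varepsilon_p=k_p-\sqrt{\Delta_p}$ in the quadratic algebra $\Q_p[Y]/(Y^2-\Delta_p)$. Up to isomorphism this algebra does not depend on $t_p$, and $A(c+a_p)$ is a square in it.

As $t_p\to0$, the ratio $(c+a_p\varepsilon_p)/(c+a_p)$ tends to 1, so it is eventually a square. Hence for small $t_p$ we can write
$$c+a_p\varepsilon_p=A(r_p+q_p\varepsilon_p)^2,\qquad r_p,q_p\in\Q_p.$$
Comparing coefficients shows that $(a_p,k_p,r_p,q_p)$ satisfies \eqref{eq:rq}. Taking norms shows that, for $p=p_0$ and $t_p$ small, the norm of $r_p+q_p\varepsilon_p$ has valuation one.

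\medskip\noindent\emph{Step 2. Choice of $r$ and $q$.}
The solutions of $c=A(r^2-q^2)$ are parametrized by $e=r+q\neq0$, with $r-q=c/(Ae)$. Given $e$ and $t$, define $a$ by \eqref{eq:rq}. By continuity, if $(e,t)$ is close enough to $(r_p+q_p,t_p)$ for every $p\in S$, then
\begin{itemize}
\item $p\mid t$ and $a\equiv a_p\pmod p$ for all $p\in S$, and $a\equiv a_2\pmod 8$;
\item $r^2+2krq+q^2$ has valuation one at $p_0$.
\end{itemize}
By Dirichlet's theorem we can take such an $e$ of the form
$$e=p_1\prod_{p\in S}p^{v_p(r_p+q_p)},$$
with a prime $p_1\notin S$. This fixes $r$ and $q\neq0$. Both are integral outside $S\cup\{p_1\}$. Let $S'$ be the finite set of primes outside $S\cup\{p_1\}$ that divide $q$.

\medskip\noindent\emph{Step 3. Choice of $t$.}
We require that $t+1$ be prime, that $t$ be close to $t_p$ for $p\in S$, that $p_1^3\mid t$, and that $k\equiv0\pmod p$ for $p\in S'$. The congruences confine $t+1$ to a reduced residue class, to a modulus composed of primes in $S\cup S'\cup\{p_1\}$. As $6\mid t$, condition \eqref{eq:t} holds. We have
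$$a=\frac A2\Bigl(e-\frac c{Ae}\Bigr)\Bigl((1+k)e+(1-k)\frac c{Ae}\Bigr).$$
The two brackets have valuations $-1$ and $1$ at $p_1$, so $a$ is a unit at $p_1$. Therefore $a$ is an admissible integer. It is a linear function of $t$ with positive slope.

If $p\mid a$, then $p\nmid\Delta$. Indeed, $p$ lies outside $S\cup\{p_1\}$. If $p\in S'$, then $\Delta\equiv-1$. If $p\notin S'$, then $r+kq\equiv0$. In that case $k\equiv\pm1$ is impossible, because $r\pm q$ are units.

Put
$$W(t)=\sum_{p\mid a,\ p\notin S'}\frac1p.$$
Each prime that can occur in this sum divides $a$ for a single class of $t$ modulo $p$. Average over those of our $t$ that lie in $[T/2,T]$. For $p\le T^{1/2}$ we use the Brun--Titchmarsh inequality, and larger primes contribute $O(T^{-1/2})$. The average of $W(t)$ is then at most
$$\sum_{p>B}\frac5{p(p-1)}+o(1)\le\frac5B+o(1).$$
So $\gg T/\log T$ of these $t$ satisfy $W(t)\le11/B$. By Theorem \ref{th:BK} and Lemma \ref{lem:hilbert}, we can choose one of them for which $a$ is a positive curvature of $P$ and $k$ is generic. Fix a circle of curvature $a$.

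\medskip\noindent\emph{Step 4. Conclusion.}
The bad primes lie in $S\cup\{p_1\}$ or divide $a$. Let $x\in\Z\cap\mathcal N$ and $n=\Phi(x)$. By Lemma \ref{lem:local}, $n$ is soluble
\begin{itemize}
\item at every $p\in S$, by parts (a) and (b), since $k\equiv1\pmod p$;
\item at $p_1$, unless $p_1\mid n+a$, by part (b);
\item at every $p\in S'$, by part (c), since $-\Delta\equiv1\pmod p$;
\item at every other $p\mid a$, unless $p\mid n$, by part (c).
\end{itemize}
The two exceptions define a closed set $\mathcal Z\subset\mathcal N$. They involve only primes outside $S$, and modulo each such prime $\Phi$ takes a given value at most $D$ times. By independence,
$$\m(\mathcal Z)\le2D\Bigl(\frac1{p_1}+W(t)\Bigr)\m(\mathcal N)\le\frac{24D}B\,\m(\mathcal N).$$

The group $\Psi$ is trivial. If $G$ is not special, this holds because $k$ is generic. If $G$ is special, take $\xi\in\Z_{p_0}[i]^\times\subset U$ whose norm is a non-residue. Since $\Nm_{K/\Q}\,\mu$ has valuation one at $p_0$, equation \eqref{eq:psi0} gives $\psi_0(\xi)=-1$.

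By Proposition \ref{prop:flip}, the set $X\cap\mathcal N$ lies in the closed set $\mathcal Z\cup(\Zh\setminus\mathcal V)$. This proves \eqref{eq:goal}.

\subsection{The case $c=0$.}\label{sec:c0}
After rescaling $G$ we may assume $\Phi=uG^2$, with $u$ a squarefree positive integer. Then $G(\Z)\subset\Z$. If $un^2$ is an obstructed family, then $X$ is empty. So assume that it is not.

Fix an admissible class $n_0$ modulo 24 that is attained by $\Phi$. Let $\mathcal N$ be the set of $x\in\Zh$ with $\Phi(x)\equiv n_0\pmod{24}$. It suffices to show that $\m(\overline X\cap\mathcal N)=0$. We look for a large prime $\ell$ with the following properties.
\begin{enumerate}
\item[(i)] $\ell\equiv a_0\pmod{24}$, with $a_0$ as in \eqref{eq:a0}.
\item[(ii)] $\chi_2=\leg u\ell$ if $\ell\equiv1\pmod4$, and $\chi_2=\leg{2u}\ell$ if $\ell\equiv3\pmod4$.
\item[(iii)] If $u=1$, $G$ is special, and $\gamma$ has odd valuation at some prime $p'\ge5$ (we fix one), then $p'\nmid(36\ell+1)(144\ell+1)$.
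\end{enumerate}
Condition (iii) excludes at most two non-zero classes modulo $p'$. If $u$ has a prime factor greater than 3, then (ii) can be arranged by choosing the class of $\ell$ modulo $u$.

If $u\mid6$, the symbol in (ii) is determined by (i). In types $(8,7)$ and $(8,11)$ the value $u=1$ does not occur. In these types $u=3$ forces $n_0\equiv3$, and hence $\ell\equiv7$, modulo 8. The symbol therefore takes the following values.
\begin{center}
\begin{tabular}{c|cccccc}
 & $(6,1)$ & $(6,5)$ & $(6,13)$ & $(6,17)$ & $(8,7)$ & $(8,11)$\\ \hline
$u=1$ & $+$ & $+$ & $+$ & $+$ & & \\
$u=2$ & $+$ & $-$ & $-$ & $+$ & $+$ & $+$\\
$u=3$ & $+$ & $-$ & $+$ & $-$ & $-$ & $+$\\
$u=6$ & $+$ & $+$ & $-$ & $-$ & $-$ & $+$
\end{tabular}
\end{center}
Comparing with Theorem \ref{th:HKRS}, we see that $un^2$ is obstructed exactly when $\chi_2$ differs from this sign. So (ii) holds by our assumption.

Thus (i)--(iii) hold for all primes $\ell$ in a suitable reduced residue class. Put
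$$a=\ell,\qquad t=36u\ell,\qquad q=-r=\frac1{24u}.$$
Then \eqref{eq:rq} holds with $A=u$ and $c=0$, and
$$\mu=\frac{\varepsilon-1}{24u},\qquad\Nm_{K/\Q}\,\mu=-\frac\ell u.$$
By Lemma \ref{lem:sieve} with $w=36u$, condition \eqref{eq:t} holds for $\gg T(\log T)^{-3/2}$ primes $\ell\le T$ in our class. By Theorem \ref{th:BK} and Lemma \ref{lem:hilbert}, we can choose an arbitrarily large one for which $\ell$ is a curvature of $P$ and $k$ is generic. Fix a circle of curvature $\ell$.

The bad primes are those dividing $6u\ell$, and all of them divide $t$. Let $x\in\Z\cap\mathcal N$ with $\ell\nmid G(x)$, and put $n=\Phi(x)$. By \eqref{eq:a0} and Lemma \ref{lem:local}(a),(b), $n$ is soluble at 2 and 3. At a prime $p\ge5$ dividing $u$ we have $n+k\ell\equiv\ell\not\equiv0$, so part (b) applies. Finally, (ii) and \eqref{eq:chi2} give
$$\leg{\rho n}\ell=\leg{\rho u}\ell=1,$$
so $n$ is soluble at $\ell$ by part (d). Hence a standard $s$ exists.

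It remains to prove the following claim.

\medskip\noindent\emph{Claim. If $x\in\Z\cap\mathcal N\cap\mathcal V$ and $\ell\nmid G(x)$, then $\Phi(x)$ is not sporadic.}

\medskip\noindent
The Claim gives $\m(\overline X\cap\mathcal N)\le D/(\ell-1)$, and $\ell$ can be taken arbitrarily large. If $\Psi$ is trivial, the Claim is Proposition \ref{prop:flip}. So we may assume that $G=\gamma G_1^2$ is special and that $\Psi=\{1,\psi_0\}$.

\subsection{Fourth powers.}
Under this assumption $\psi_0$ is trivial on $U$. By \eqref{eq:psi0},
$$\psi_0(\xi)=(|\xi|^2,-u\ell)_p\qquad\text{for }\xi\in(\Q(i)\otimes\Q_p)^\times.$$
This rules out the following cases.
\begin{itemize}
\item An odd prime $p$ divides $u$. Then a unit $\xi$ of $\Z_p[i]$ with non-residue norm has $\psi_0(\xi)=-1$.
\item $u=2$. Then $\xi=2+i$ at $p=2$ has $\psi_0(\xi)=(5,-2\ell)_2=-1$.
\item $u=1$ and $\ell\equiv5\pmod8$. Then $\xi=1+i$ at $p=2$ has $\psi_0(\xi)=(2,-\ell)_2=-1$.
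\item $u=1$ and the prime $p'$ of (iii) exists. Then $p'\nmid2\ell\Delta$, and $2\gamma\mu$ has odd valuation at the primes of $L$ above $p'$. So $\psi_0$ is non-trivial on the units of $\mathcal O_L\otimes\Z_{p'}$.
\end{itemize}
Recall that $u=1$ forces $\ell\equiv1\pmod4$. We are left with the case where $u=1$, $\ell\equiv1\pmod8$, and $|\gamma|$ is a square times a divisor $\gamma_0$ of 6. Here $P$ has type $(6,1)$ or $(6,17)$, and $\chi_2=1$ by (ii). Every value of $\Phi$ has the form $\gamma_0^2n^4$. If this family is obstructed for $P$, there is nothing to prove. Assume that it is not.

We compare $P$ with a second packing. Write $\Lambda=\Z\lambda+\ell\Z[i]$. By \eqref{eq:rho}, $\lambda$ is prime to $\ell$. Choose $\xi\in\Z[i]$ such that $|\xi|^2$ is a non-residue modulo $\ell$, and put
$$\Lambda'=\Z\lambda'+\ell\Z[i],\qquad\lambda'\equiv\lambda\bar\xi/\xi\pmod\ell.$$
By Lemma \ref{lem:spinor}, $\Lambda'$ is the lattice of a circle of curvature $\ell$ in a primitive packing $P'$. The residue of $\ell$ modulo 24 determines the type, so $P'$ has the same type as $P$. Since $|\lambda'|^2\equiv|\lambda|^2$, it also has $\chi_2=1$. By \eqref{eq:chi4},
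$$\chi_4(P')=\chi_4(P)\left[\frac\xi\ell\right]^{-2}=\chi_4(P)\leg{|\xi|^2}\ell=-\chi_4(P).$$
In each of the two types, Theorem \ref{th:HKRS} obstructs $\gamma_0^2n^4$ for exactly one of the signs $\chi_4=\pm1$. So this family is obstructed for $P'$.

Carry out the construction of Section \ref{sec:norm} for $\Lambda'$, with the same $t$, $h$, $r$ and $q$. The resulting lattice $\M'$ agrees with $\M$ away from $\ell$, and $\M'_\ell=(\bar\xi/\xi)\M_\ell$. Therefore $U$, $\mathcal C$, $\Psi$ and $\mathcal V$ are unchanged.

Let $x$ be as in the Claim, and let $s$ be standard for $\M$. Multiplying $s_\ell$ by $\bar\xi/\xi$ gives an element $s'$ that is standard for $\M'$. Moreover,
$$\psi_0(\inv s')=\psi_0(\inv s)\cdot(|\xi|^2,-\ell)_\ell=-\psi_0(\inv s).$$
If $\psi_0(\inv s')=1$, then Proposition \ref{prop:flip} makes $\Phi(x)$ a curvature of $P'$. This contradicts Theorem \ref{th:HKRS}. Hence $\psi_0(\inv s)=1$, and Proposition \ref{prop:flip} shows that $\Phi(x)$ is a curvature of $P$. This proves the Claim and completes the proof of Theorem \ref{th:main}.\qed

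\section{Proof of Theorems \ref{th:squares} and \ref{th:powers}}

\subsection{Square classes.}
Apply Theorem \ref{th:main} to $\Phi=ux^2$. For $x\neq0$ the number $ux^2$ lies in no obstructed quadratic family. It can lie in an obstructed quartic family only if $x=\pm\gamma_0y^2$ with $\gamma_0\mid6$ and $y\in\Z$. The integers in a fixed square class occupy $(p+1)/2$ residues modulo each large prime $p$, so they form a negligible set. A finite union of negligible sets is negligible, and Theorem \ref{th:squares} follows.\qed

\subsection{General powers.}
Let $n_1=vy^d>0$ be admissible and in no obstructed family. Put
$$\Phi(x)=n_1(24x+1)^{2d}=v\bigl(y(24x+1)^2\bigr)^d.$$
Every value of $\Phi$ is admissible. It lies in the square class of $n_1$, and so in no obstructed quadratic family.

If $d$ is even, then $\Phi(x)/n_1$ is a fourth power, so $\Phi(x)$ lies in no obstructed quartic family either. If $d$ is odd, then $\Phi(x)$ can lie in such a family only when $24x+1$ belongs to one of finitely many square classes. These $x$ have density zero.

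By Theorem \ref{th:main}, $\Phi(x)$ is a curvature of $P$ for a set of $x$ of density one. This proves Theorem \ref{th:powers}.\qed

\end{document}
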